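\documentclass[11pt,reqno]{amsart}
\usepackage[margin=32mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\e}{\mathfrak e}
\newcommand{\LL}{\mathfrak L}
\newcommand{\QQ}{\mathfrak Q}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\UU}{\mathcal U}
\newcommand{\Ce}{\mathcal C}
\newcommand{\ox}{\otimes}
\newcommand{\Lh}{\widehat L}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}

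\begin{document}

\title[Quantum current algebras on symplectic surfaces]{Quantum current algebras, symplectic surfaces, and a properad of local operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Quantum toroidal algebras, affine Yangians and deformed double current algebras quantize the Lie algebras of maps from three particular surfaces to a simple Lie algebra $\g$.

We show that a flat formal quantization exists for every smooth affine symplectic surface $X$ and every $\g$ of rank at least two. It deforms the enveloping algebra of the central extension of $\g\ox\mathcal O(X)$ by two-forms. Without the central extension, the deformation is obstructed at second order.

The main tool is a dg properad of operations on $\mathcal O(X)$ which are supported, in the derived sense, on the diagonals.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

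\section{Introduction}

\subsection{Current algebras and their quantizations}
Many important quantum groups are quantizations of current algebras. Let $\g$ be a simple Lie algebra over $\CC$, with Killing form $(-,-)$ and Casimir tensor $C=\sum_i e_i\ox e^i$. Recall that the Yangian \cite{Dr} deforms $U(\g[z])$ in the direction of the $1$-cocycle
\[ xf\longmapsto \Bigl[\,xf(z)\ox1+1\ox xf(w),\ \frac{C}{z-w}\,\Bigr]. \]
Here and below, $xf$ stands for $x\ox f$.

Now let $X=\Spec A$ be a smooth connected affine surface with a symplectic form, and let $L=\g\ox A$. The diagonal of $X\times X$ has codimension two, so no function has a pole along it. As in the theory of higher current algebras \cite{FHK}, the polar part is found one cohomological degree higher. It therefore gives a $2$-cocycle, and deforms the product rather than the coproduct.

Explicitly, there is a Hochschild $2$-cocycle $\beta=\beta'\ox\beta''$ of $A$ with values in $A\ox A$, unique up to coboundaries, such that
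\begin{equation}\label{beta}
\beta'(f,g)\beta''(f,g)-\beta'(g,f)\beta''(g,f)=\{f,g\}.
\end{equation}
From it one obtains the \emph{Casimir cocycle} $\theta:\Lambda^2L\to S^2L\subset U(L)$,
\begin{equation}\label{theta}
\theta(xf,yg)=\sum_i\bigl([x,[y,e_i]]\beta'(f,g)\bigr)\cdot\bigl(e^i\beta''(f,g)\bigr)-(xf\leftrightarrow yg).
\end{equation}
For $X=\CC^2$, this is the quadratic term in the defining relations of the deformed double current algebra \cite[Definition 2.2]{GY}, up to normalization.

The problem we consider is whether this first-order deformation can be continued to all orders. As for $\CC^2$, one has to allow a central extension. Let $Z$ be a copy of $A\cong\Omega^2(X)$, and let $\Lh=L\oplus Z$, with $Z$ central and
\[ [xf,yg]=[x,y]fg+(x,y)\{f,g\}. \]
Our main result is the following.

\begin{thm}\label{main}
Let $\g$ have rank at least two, and let $X$ be any smooth connected affine symplectic surface. There is an associative $\CC[[\hbar]]$-bilinear product on $U(\Lh)[[\hbar]]$, deforming the usual one, whose first-order class in
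\[ HH^2(U(\Lh))=H^2(\Lh,U(\Lh)) \]
maps to the class of $\theta$ in $H^2(\Lh,U(L))$. The latter class is nonzero.
\end{thm}

Since $\theta$ takes values in the summand $S^2L$ of $U(L)$, the deformation does not come from a deformation of the Lie algebra. The central extension cannot be omitted:

\begin{thm}\label{obstructed}
Under the same hypotheses, the first-order deformation of $U(L)$ defined by $\theta$ does not extend to second order.
\end{thm}

\subsection{Earlier work}
Ginzburg, Kapranov and Vasserot introduced quantum toroidal algebras in the search for a Langlands theory for surfaces \cite{GKV}. These algebras correspond to $(\CC^\times)^2$. Their degenerations, the affine Yangians and deformed double current algebras, correspond to $\CC\times\CC^\times$ and $\CC^2$ \cite{Gu,GY}. All three are defined by generators and relations in global coordinates, and flatness is a separate question; see \cite{Gu} for type $A$ and \cite{GRW} for simply-laced affine Yangians. For $\mathfrak{gl}_n$, Costello obtains such algebras from five-dimensional noncommutative Chern--Simons theory, which he quantizes by a cohomological argument \cite{Co1,Co2}.

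Etingof and Oblomkov \cite{EO} constructed analogs of Cherednik algebras for all affine symplectic surfaces with $H^1(X,\CC)=0$. By Schur--Weyl duality this suggests that quantum current algebras should exist for such surfaces, at least in type $A$. To our knowledge no construction was known for general $\g$ and $X$. Theorem~\ref{main} requires no coordinates or symmetries of $X$, and no condition on its topology.

Let us also say what we do not prove. We give no presentation of the algebras, and we do not treat $\mathfrak{sl}_2$. The extension $\Lh$ is the push-out of the universal central extension \cite{Ka} along $d:\Omega^1/dA\to\Omega^2$. The two agree when $H^1(X,\CC)=H^2(X,\CC)=0$; otherwise we make no claim about the universal one.

\subsection{The properad of local operations}
The group $HH^3(U(\Lh))$ is large, because it contains cup products of vector fields on $X$. Such classes involve several independent points of $X$, whereas $\theta$ originates on the diagonal. We therefore carry out the deformation theory with supports on the diagonals.

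To that end we construct a dg properad of such operations, in Theorem~\ref{properad}. It is an algebraic counterpart of the quasilocal operations of Johnson-Freyd \cite{JF}. Its construction combines the description of differential operators by local cohomology \cite{SV} with Koszul cellular approximation \cite{DG}. The Kontsevich--Shoikhet $L_\infty$ structure on polyvector fields \cite{Sh} is given by connected graphs without directed cycles, so it makes sense in any dg properad. This gives a local deformation complex.

\subsection{The role of the centre}
The local complex still has an obstruction at second order. We cancel it by letting $Z$ act on $L$ by Hamiltonian vector fields, with a particular nonzero coefficient. This is the analog of the noncommutativity in Costello's theory. We find the coefficient by mapping to the quotient of $U(\g)$ by the Joseph ideal; in type $A$ the corresponding map is the one-particle case of the Schur--Weyl functor of \cite{Gu}. Once $Z$ acts in this way, all the higher obstructions can be removed.

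\subsection{Outline}
Section~\ref{s:casimir} describes the Casimir cocycle. The properad is introduced in Section~\ref{s:properad}, and the local deformation complex in Section~\ref{s:KS}. We compute the required cohomology in Section~\ref{s:coh}. The obstructions are analysed in Section~\ref{s:obs}, where we prove Theorem~\ref{obstructed}. Theorem~\ref{main} is proved in Section~\ref{s:all}. The appendix contains the construction of the properad.

\section{The Casimir cocycle}\label{s:casimir}
We work over $\CC$, and $\g$ has rank at least two throughout. Let $G=\Aut\g$, let $\h$ be a Cartan subalgebra and $\alpha_0$ the highest root. We write $T$ for the module of vector fields on $X$, $\pi\in\Lambda^2T$ for the Poisson bivector, and $H_f=\{f,-\}$. The symmetrized product is $x\circ y=\frac12(xy+yx)$.

\subsection{Delta functions}
Let $J_k\subset A^{\ox k}$ be the ideal of the small diagonal. Let $\Ce_k\to A^{\ox k}$ be the extended \v Cech complex of a finite $\Sy_k$-stable set of generators of $J_k$. It computes local cohomology, so its only cohomology is
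\[ \delta_k:=H^{2k-2}_{J_k}(A^{\ox k}). \]
Thus $\delta_1=A$. We write $\delta=\delta_2$, and regard it as an $A$-module through the first factor unless stated otherwise. On an affine open set with \'etale coordinates $u_1,u_2$ we have $\delta=A[\zeta_1,\zeta_2]$, with $1\ox u_j-u_j\ox1$ acting as $\partial/\partial\zeta_j$.

There are isomorphisms
\[ HH^0(A,\delta)\cong HH^2(A,A\ox A)\cong HH^2(A,A)\cong\Lambda^2T. \]
The first holds because the bimodule $A$ is $J_2$-torsion. The second holds because $HH^2(A,-)$ is right exact and is killed by $J_2$. Let $\delta_\pi\in\delta$ and $[\beta]$ correspond to $\pi$, normalized as in \eqref{beta}. These isomorphisms commute with derivations of $A$, so
\begin{equation}\label{invariance}
(H_f\ox1+1\ox H_f)\,\delta_\pi=0\qquad\text{for all }f\in A.
\end{equation}

\subsection{The cocycle}
Define $s\in\End(S^2\g)$ by
\[ s(x\circ y)=\sum_i[x,[y,e_i]]\circ e^i=-\sum_i[e_i,x]\circ[e^i,y]. \]
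On a summand with Casimir eigenvalue $\varepsilon$ it acts as $1-\varepsilon/2$. In particular it acts as $-(\alpha_0,\alpha_0)$ on the irreducible summand $V(2\alpha_0)$.

\begin{lem}\label{casimir}
\begin{enumerate}[(i)]
\item The cochain $\theta$ is a cocycle. Its class is the image of $C\ox\delta_\pi$ under
\[ H^0(L,\g\ox\g\ox\delta)=H^2(L,\g\ox\g\ox\Ce_2)\to H^2(L,S^2L). \]
\item The restriction map $S^2L\to S^2\g\ox A$ sends $\theta(xf,yg)$ to $s(x\circ y)\{f,g\}$.
\item The class of $\theta$ in $H^2(\Lh,S^2L)$ is nonzero.
\end{enumerate}
\end{lem}
\begin{proof}
Identify $\g\ox\g$ with $\End\g$, so that $C$ is the identity. For an $A$-bimodule $N$, the element $xf$ acts on $\End\g\ox N$ by the commutator with $\ad x\ox f$. Hence sending a Hochschild cochain $b$ with values in $N$ to
\[ (x_1f_1,\dots,x_af_a)\mapsto\sum_{\sigma\in\Sy_a}\sgn(\sigma)\,\ad x_{\sigma1}\cdots\ad x_{\sigma a}\ox b(f_{\sigma1},\dots,f_{\sigma a}) \]
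defines a map of complexes, natural in $N$. It sends $\delta_\pi$ to $C\ox\delta_\pi$, and $\beta$ to a cocycle projecting to $\theta$. This proves (i). Part (ii) follows from \eqref{beta}.

For (iii), choose $f,g$ vanishing at a point where $\{f,g\}\ne0$, and let $x$ be a highest root vector. The elements $xf$ and $xg$ commute in $\Lh$, and they act by zero on the evaluation module $S^2\g$ at that point. So every coboundary with values in this module vanishes on $(xf,xg)$. By (ii), $\theta$ does not.
\end{proof}

\section{The properad of local operations}\label{s:properad}
Recall that a dg \emph{properad} consists of complexes $\PP(a,k)$ of operations with $a$ inputs and $k$ outputs, with actions of $\Sy_a\times\Sy_k$, and with associative compositions along connected graphs without directed cycles. We always take $a\ge0$ and $k\ge1$. The basic example is
\[ \EE(a,k)=\Hom_\CC(A^{\ox a},A^{\ox k}). \]

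The space $\Hom_\CC(A^{\ox a},\delta_k)$ is a module over $A^{\ox(a+k)}$. Let $\Diff(a,k)$ be the submodule of elements killed by a power of $J_{a+k}$. These are the polydifferential operators with values in $\delta_k$:
\[ \Diff(a,k)=\DD^{\ox_Aa}\ox_A\delta_k, \]
where $\DD$ is the flat $A$-module of differential operators on $X$. The spaces $\Diff(a,1)$ form the usual operad of polydifferential operators, a subproperad of $\EE$.

\begin{thm}\label{properad}
There is a dg properad $\PP$ containing the operad $\Diff(-,1)$, with a surjective map $\PP\to\EE$ extending the inclusion, such that in the diagram
\begin{equation}\label{zigzag}
\PP(a,k)\longleftarrow\Ce_k\ox_{A^{\ox k}}\PP(a,k)\longrightarrow\Hom_\CC(A^{\ox a},\Ce_k)
\end{equation}
the left arrow is a quasi-isomorphism and the right arrow induces
\[ H^j(\PP(a,k))\cong\begin{cases}\Diff(a,k)&j=2k-2\\0&\text{otherwise.}\end{cases} \]
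Both arrows commute with the maps to $\EE(a,k)$, and with composition with $\Diff(-,1)$ at inputs and at outputs.
\end{thm}
\begin{proof}
See Appendix~\ref{appendix}.
\end{proof}

\section{The local deformation complex}\label{s:KS}

\subsection{The Kontsevich--Shoikhet structure}
For a vector space $V$, let
\[ \mathfrak T(V)=\bigoplus_{a\ge0,\,k\ge1}\Hom(\Lambda^aV,S^kV)[-a]. \]
We grade $L_\infty$ algebras like the Hochschild complex, so Maurer--Cartan elements have degree $2$.

\begin{thm}[Shoikhet \cite{Sh}; see also \cite{Wi,MW}]\label{shoikhet}
There is an $L_\infty$ structure $(\ell_m)$ on $\mathfrak T(V)$ in which $\ell_2$ is the Schouten bracket and $\ell_m=0$ for odd $m$. Each $\ell_m$ is a finite linear combination of compositions along connected graphs with $m$ vertices and $2m-3$ internal edges, with no multiple edges and no directed cycles. There is an $L_\infty$ morphism $\UU$ from it to the Hochschild complex of $S(V)$. Its linear term is the Hochschild--Kostant--Rosenberg map, and its components are finite combinations of Kontsevich graphs with no directed cycles.
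\end{thm}

In \cite{Sh} the space $V$ is graded, with finite-dimensional pieces. However, the coefficients do not depend on $V$, and the $L_\infty$ relations are identities between graphs. So the theorem holds for every $V$, and the operations $\ell_m$ make sense for every dg properad.

Let $\mu$ be a Lie bracket on $V$. Call a \emph{leg} of a graph an input or output which is not on an internal edge. A nonempty graph without directed cycles, all of whose vertices have outputs, has an output leg. Each copy of $\mu$ added to one of the graphs above lowers the polynomial degree of the result by one. It follows that $\mu$ is a Maurer--Cartan element and that twisting by it involves only finite sums. It also follows that its star product satisfies $v*w=vw+\frac12\mu(v,w)$ for $v,w\in V$. Thus the star product algebra is $U(V)$.

We get a twisted $L_\infty$ morphism $\UU^\mu$ to the Hochschild complex of $U(V)$. The isomorphism $HH^\bullet(U(V),-)\cong H^\bullet(V,-)$ is given by restriction to $V$ and antisymmetrization. By the same count, it sends $\UU^\mu_1(\phi)$, for $\phi:\Lambda^aV\to S^kV$, to
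\begin{equation}\label{leading}
\phi+\bigl(\text{terms with values in }S^jV,\ 1\le j<k\bigr).
\end{equation}

\subsection{The $L_\infty$ algebra $\LL$}
It is convenient to start without the central term. Let $\e=\g\oplus\CC$ and
\[ E=\e\ox A=L\oplus Z, \]
and from now on let $\mu$ be the bracket for which $Z$ is an abelian direct summand. Define $\LL=\bigoplus_{k\ge1}\LL_k$, where
\[ \LL_k=\prod_{a\ge0}\Bigl(\PP(a,k)\ox\Hom_G(\e^{\ox a},\e^{\ox k})\ox\sgn_a\Bigr)^{\Sy_a\times\Sy_k}[-a]. \]
We give $\LL$ the differential of $\PP$ and the operations $\ell_m$, and then twist by $\mu$. Write $d$ for the twisted differential and $[-,-]$ for the twisted binary bracket. The map $\PP\to\EE$ gives a strict surjection of twisted $L_\infty$ algebras $\LL\to\mathfrak T(E)^G$.

If the vertices $v$ of a graph in $\ell_m$ have $k_v$ outputs, then its number $k$ of output legs satisfies
\begin{equation}\label{count}
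k-1=\sum_v(k_v-1)-(m-2).
\end{equation}
Recall that $m$ is even. Hence $d$ is the sum of a part $d_0$ preserving $k$ and of terms lowering $k$ by a positive even number. Here $d_0$ is the differential of $\PP$ plus the Chevalley--Eilenberg differential. In particular $\LL_1$ and $\LL_2$ are subcomplexes. Likewise, the bracket of $\LL_1$ with $\LL_1\oplus\LL_2$ is just the Schouten bracket.

\begin{lem}\label{low}
The group $H^j(\LL_k,d_0)$ is the cohomology in degree $j-2k+2$ of the complex of $G$-invariant polydifferential cochains of $E$ with values in $(\e^{\ox k}\ox\delta_k)^{\Sy_k}$. The Schouten bracket with classes in $\LL_1$ is computed on these cochains. The inclusion $\LL_1\oplus\LL_2\subset\LL$ is bijective on $H^j$ for $j\le3$ and injective on $H^4$.
\end{lem}
\begin{proof}
The filtration of $\LL_k$ by $a$ is complete. So by Theorem~\ref{properad} we may replace each $\PP(a,k)$ first by its truncation $\tau_{\le2k-2}$ and then by $\Diff(a,k)$. Both steps commute with composition with $\Diff(-,1)$, and every class in $\LL_1$ has a representative in that operad. Finally, filtering by $k$ shows that $\LL/(\LL_1\oplus\LL_2)$ has no cohomology below degree $4$.
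\end{proof}

Each input and output has type $L$ or type $Z$. Let $p$ be the number of inputs of type $Z$, and $q$ the number of outputs of type $Z$. Call an operation \emph{pure} if all its inputs and outputs have type $Z$, and \emph{mixed} otherwise.

The differential $d$ preserves $p$ and $q$, since $\mu$ involves only $L$. It preserves the pure operations, since no copy of $\mu$ can be attached to them. It also preserves the mixed ones. Indeed, in a graph with no legs of type $L$, following the edges forwards and backwards from a copy of $\mu$ would give a directed cycle through the one remaining vertex.

\subsection{Normalization on constants}
Let $\LL'\subset\LL$ be the kernel of the surjection
\[ \LL\to\mathfrak T(E)^G\to\QQ:=\bigoplus_{a\ge0,\,k\ge1}\Hom_G(\Lambda^a\g,S^kE)[-a] \]
given by restriction to $\g\subset L$. It is closed under all the twisted operations. To see this, feed elements of $\g$ into a graph, and order its vertices compatibly with the edges. The first vertex which is not a copy of $\mu$ receives only elements of $\g$, so it vanishes.

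Call a class in $H^3(\LL)$ \emph{normalized} if it has a representative in $\LL'$.

\begin{lem}\label{normal}
\begin{enumerate}[(i)]
\item For $k=1,2$, every class in $H^2(\LL_k)$ has a representative in $\LL'\cap\LL_k$.
\item If a $3$-cocycle in $\LL'$ has at most $K$ outputs and is exact in $\LL$, then it has a primitive in $\LL'$ with at most $K$ outputs.
\item The component in $H^3(\LL_1)$ of a normalized class restricts to zero in $H^3(\g,E)$.
\end{enumerate}
In (i) and (ii) one may preserve $p$, $q$ and purity.
\end{lem}
\begin{proof}
By Whitehead's lemma, $H^2(\g,S^kE)=0$. So every subquotient of the filtration of $\QQ$ by $k$ has vanishing $H^2$. This gives (i) and (iii). It also reduces (ii) to the same statement for $\LL$, which follows from Lemma~\ref{low}. All the maps involved respect $p$, $q$ and purity.
\end{proof}

\section{Cohomology in low degrees}\label{s:coh}
Let $\HH^j(N)$ be the cohomology of the $G$-invariant polydifferential cochains of $L$ with values in $N$. We need it for the trivial module $A$, for $L$, and for $M=\g\ox\g\ox\delta$. These complexes are $A$-linear. Tensor operations on $\DD$, $T$, $\delta$ and the groups $\HH^j$ are taken over $A$ from now on. Let
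\[ c(xf,yg)=(x,y)\{f,g\}. \]

\begin{prop}\label{coh}
\begin{enumerate}[(a)]
\item $\HH^0(A)=A$ and $\HH^1(A)=0$. Composition with $c$ gives $\DD\cong\HH^2(A)$. The restriction map $\HH^3(A)\to H^3(\g,A)$ and the cup product $S^2\HH^2(A)\to\HH^4(A)$ are injective.
\item $\HH^0(L)=\HH^2(L)=0$ and $\HH^1(L)=T$. The cup product $\HH^2(A)\ox T\to\HH^3(L)$ is an isomorphism, and $\HH^3(L)\to H^3(L,L)$ is injective.
\item $\HH^0(M)=A\cdot(C\ox\delta_\pi)$ and $\HH^1(M)=0$.
\end{enumerate}
\end{prop}

Part (a) is close to results of Kassel and Cathelineau \cite{Ka,Ca}. The rest of this section is the proof.

\subsection{Invariant tensors}
\begin{lem}\label{tensors}
\begin{enumerate}[(i)]
\item The space $\Hom_G(\g^{\ox2},\g)$ is spanned by the bracket.
\item The space $\Hom_G(\g^{\ox3},\g)$ is the direct sum of the span of the Lie monomials, the span of the three maps $(x_i,x_j)x_l$, and a space $Q$ of symmetric maps.
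\item Let $\psi\in\Hom_G(S^3\g,\g)$. If $\alpha(\psi(h,h,\alpha^\vee))=0$ for every root $\alpha$ and every $h\in\ker\alpha\subset\h$, then $\psi=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) is standard. The additional symmetric product in type $A$ changes sign under $x\mapsto-x^t$.

By Kostant's theorem \cite{Ko}, $\Lambda^2\g=\g\oplus\bigoplus V(2\alpha_0-\alpha_i)$, where $\alpha_i$ runs over the simple roots not orthogonal to $\alpha_0$. There is one such root, except in type $A$, where there are two and $G$ exchanges the summands. Each $V(2\alpha_0-\alpha_i)$ occurs only once in $\g\ox\g$, since $\dim\g_{\alpha_0-\alpha_i}=1$. Therefore the $G$-maps $\g^{\ox3}\to\g$ which are skew in their first two arguments form a space of dimension two. It has basis $[[x,y],z]$ and $(x,z)y-(y,z)x$; these are independent because only the first vanishes on $\h$. Any trilinear map is a sum of a symmetric map and of maps skew in two arguments, and (ii) follows.

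For (iii), the cubic form $\alpha(\psi(h,h,h))$ on $\h$ is odd under the reflection in $\alpha$. By hypothesis it is therefore $c_\alpha\alpha(h)^3$ for some $c_\alpha\in\CC$. Every root $\alpha$ belongs to a triple of roots with $\alpha+\alpha'+\alpha''=0$. The three cubic forms then sum to zero, while $\alpha^3,\alpha'^3,\alpha''^3$ are independent. So $c_\alpha=0$. Thus $\psi(x,x,x)$ vanishes on $\h$, and hence on $\g$.
\end{proof}

We also use the fact that $\mathfrak{sl}_2$, and hence $\g$, satisfies no nontrivial Lie identity of degree less than five \cite{Ra}.

\subsection{Restriction to the Cartan subalgebra}
Restrict a cochain to $\h\ox A$, and project each factor $\g$ of its value to $\h$. This \emph{Cartan restriction} kills all coboundaries, polydifferential or not, because $\h\ox A$ is abelian and acts trivially after the projection.

Fix orthonormal $h_1,h_2\in\h$. Poisson brackets span the jets of functions at each point, so a differential operator which kills all brackets is zero. Now evaluate Cartan restrictions on
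\[ (h_1f_1,h_1f_2),\qquad(h_1f_1,h_1f_2,h_2f_3),\qquad(h_1f_1,h_1f_2,h_2f_3,h_2f_4). \]
This shows, respectively, that the maps
\[ \DD\to\HH^2(A),\qquad\DD\ox T\to H^3(L,L),\qquad S^2\DD\to\HH^4(A) \]
given by composition with $c$ and cup products are injective.

\subsection{Symbols}
The remaining assertions are local on $X$, so we choose \'etale coordinates $u$. A cochain is determined by its symbol, obtained by evaluating it on the formal expressions $x^\xi=x\,e^{\xi\cdot u}$, for $\xi\in\CC^2$, and dropping the exponential. Symbols are polynomial in the $\xi$'s. We have $[x^\xi,y^\eta]=[x,y]^{\xi+\eta}$. On the second factor of $M$, the element $x^\xi$ acts by $\ad x$ together with the shift $\zeta\mapsto\zeta+\xi$. The differentials have constant coefficients, so we may assume that the symbols do too.

The cochains with values in $L$ which depend on $\g$ through Lie monomials form a subcomplex. In degrees at most four it is the Harrison complex of $A$. Since $A$ is smooth, Harrison cohomology is $T$ in degree one and vanishes in higher degrees, both for arbitrary and for polydifferential cochains. This is part of the Hochschild--Kostant--Rosenberg theorem; see \cite[Chapters 3, 4]{Lo}. Lemma~\ref{tensors}(i) now gives $\HH^j(L)$ for $j\le2$, and also
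\begin{equation}\label{harrison}
\text{every $G$-invariant cocycle $\Lambda^2L\to L$ is exact.}
\end{equation}

\emph{The group $\HH^2(A)$.} There are no invariant $1$-cochains. A $2$-cochain has symbol $(x,y)\,r_{\xi+\eta}(\xi)$, where $r_t(\xi)+r_t(t-\xi)=0$. Its differential is
\[ \pm([x_1,x_2],x_3)\sum_ir_t(\xi_i),\qquad t=\xi_1+\xi_2+\xi_3. \]
So for a cocycle, $r_t$ is additive and $r_t(t)=0$. Thus $r_t(\xi)$ is $\det(\xi,t)$ times a polynomial in $t$, and the cocycle factors through $c$.

\emph{The group $\HH^3(A)$.} A $3$-cochain has symbol $([x_1,x_2],x_3)\psi(\xi_1,\xi_2,\xi_3)$, with $\psi$ symmetric. Put $\psi_t(\xi,\eta)=\psi(\xi,\eta,t-\xi-\eta)$. The three tensors $([x_i,x_j],[x_l,x_m])$ satisfy only the Jacobi relation, so the cocycle condition gives
\[ \psi_t(\xi_1+\xi_2,\xi_3)+\psi_t(\xi_1,\xi_2)=\psi_t(\xi_1,\xi_2+\xi_3)+\psi_t(\xi_2,\xi_3). \]
This is the Harrison cocycle condition. Hence $\psi_t(\xi,\eta)=r_t(\xi)+r_t(\eta)-r_t(\xi+\eta)$ for a polynomial $r$. By the symmetry of $\psi$, the sum $r_t(\xi)+r_t(t-\xi)$ does not depend on $\xi$. After adding to $r_t$ a function linear in $\xi$, we may assume that this sum is a constant $2r_0$. Then $\psi=r_0+\sum_i(r_t(\xi_i)-r_0)$, which is cohomologous to the constant $r_0$. Constants are detected by restriction to $\g$. This proves (a).

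\emph{The group $\HH^3(L)$.} By Lemma~\ref{tensors}(ii), the symbol of a cocycle $\phi$ has the form
\[ \phi_{\rm Lie}+\sum_{\rm cyc}(x_1,x_2)x_3\,b(\xi_1,\xi_2;\xi_3)+\phi_Q. \]
Here $b$ is skew in $\xi_1,\xi_2$, and $\phi_Q$ is an alternating polynomial with values in $Q$.

Let $\alpha$ be a root, $e_\alpha$ a root vector, and $h\in\ker\alpha$. Write $\phi(h^{\xi_1},h^{\xi_2},e_\alpha^\eta)=F(\eta)e_\alpha$. The cocycle condition on $(h^{\xi_1},h^{\xi_2},(\alpha^\vee)^{\xi_3},e_\alpha^\eta)$ reads
\[ 2(h,h)\,b(\xi_1,\xi_2;\xi_3)+\alpha\bigl(\phi_Q(h,h,\alpha^\vee)\bigr)=\pm2\bigl(F(\eta+\xi_3)-F(\eta)\bigr). \]
The left side does not depend on $\eta$, so both sides are linear in $\xi_3$. Apply Lemma~\ref{tensors}(iii) to the coefficient, in
\[ \phi_Q+b(\xi_1,\xi_2;\xi_3)\sum_{\rm cyc}(x_1,x_2)x_3, \]
of any monomial not linear in $\xi_3$. It shows that both $b$ and $\phi_Q$ are linear in $\xi_3$. Then $\phi_Q$ is an alternating trilinear function on $\CC^2$, so it vanishes.

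Next take $x_1,x_2,x_3$ in the copy of $\mathfrak{sl}_2$ attached to $\alpha$, and $x_4=h\ne0$. Every Lie monomial involving $h$ vanishes, and the cocycle condition becomes
\[ ([x_1,x_2],x_3)\,h\sum_{\rm cyc}b(\xi_1+\xi_2,\xi_3;\xi_4)=0, \]
where the sum is over cyclic permutations of $1,2,3$. So the middle term of $\phi$ is a sum of cup products of scalar $2$-cocycles with vector fields. What remains is the Harrison cocycle $\phi_{\rm Lie}$, which is exact. This proves (b).

\emph{The module $M$.} Identify $\g\ox\g=\End\g$. A $0$-cochain is a polynomial $r(\zeta)$, and its differential is $\pm\ad x\,(r(\zeta+\xi)-r(\zeta))$. This gives $\HH^0(M)$. A $1$-cochain has symbol $\ad x\,\psi(\xi,\zeta)$. The tensors $\ad x\ad y$ and $\ad y\ad x$ are independent, so the cocycle condition is
\[ \psi(\xi+\eta,\zeta)=\psi(\eta,\zeta)+\psi(\xi,\zeta+\eta). \]
Then $\psi(\xi,\zeta)=r(\zeta+\xi)-r(\zeta)$ for $r(\zeta)=\psi(\zeta,0)$. This proves (c), and completes the proof of Proposition~\ref{coh}.

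\section{The obstructions}\label{s:obs}

\subsection{A small quotient of $U(\g)$}
\begin{lem}\label{joseph}
There exist a quotient $B_0$ of $U(\g)$ into which $\g$ embeds, and nonzero numbers $\lambda,\kappa$, such that
\[ s(x\circ y)+\kappa\,(x,y)=\lambda\,x\circ y\quad\text{in }B_0,\qquad\text{for all }x,y\in\g. \]
\end{lem}
\begin{proof}
For $\g=\mathfrak{sl}_n$ take $B_0=\End\CC^n=\CC\oplus\g$ and $\lambda=\frac12$.

Otherwise take the quotient by the Joseph ideal, and $\lambda=-(\alpha_0,\alpha_0)$. As a $\g$-module, this quotient is $\bigoplus_{n\ge0}V(n\alpha_0)$ \cite{Ga,BJ}. Its infinitesimal character is listed in \cite{Jo}. In the basis of fundamental weights its coordinates lie in $[0,1]$ and are not all $1$. It is therefore strictly shorter than the half-sum of the positive roots.

In both cases the Casimir element acts by a scalar $\chi\ne0$. Moreover, $s$ acts by $\lambda$ on the only nontrivial summand of $S^2\g$ which survives in $B_0$, and by $1$ on the trivial summand. So we may take $\kappa=(\lambda-1)\chi/\dim\g$.
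\end{proof}

\subsection{The first-order class}
Put $\nu=\lambda\kappa\ne0$. Regard $c$ as taking values in $Z$. Define $\mu_1:Z\ox L\to L$ and $\mu_2:\Lambda^2Z\to Z$ by
\[ \mu_1(f,yg)=y\{f,g\},\qquad\mu_2(f,g)=\{f,g\}. \]
Then
\[ \gamma=c+\nu\mu_1+\nu\mu_2 \]
is a $2$-cocycle in $\LL'\cap\LL_1$.

By Lemma~\ref{low}, the invariant elements $C\ox\delta_\pi$ and $(1\ox1)\ox\delta_\pi$ of $\e^{\ox2}\ox\delta$ define classes in $H^2(\LL_2)$. (They are symmetric, since the flip acts by $-1$ on the normal bundle of the diagonal, which has rank two.) Choose cocycles $\theta_L,\theta_Z\in\LL'\cap\LL_2$ representing them, where $\theta_L$ has $p=q=0$ and $\theta_Z$ is pure with no inputs. Set
\[ \Theta=\gamma+\theta_L+\nu^{-1}\theta_Z. \]

Since $\EE$ is concentrated in degree zero, $\theta_Z$ maps to zero in $\mathfrak T(E)$. By \eqref{zigzag} and Lemma~\ref{casimir}(i), $\theta_L$ maps to a cocycle cohomologous to $\theta$. By \eqref{leading} and \eqref{harrison}, $\UU_1^\mu$ does not change this class. Hence the image of $\Theta$ in $HH^2(U(E))$ is the class of $\theta+\gamma$.

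\subsection{The second-order obstruction}
\begin{prop}\label{square}
We have $[\Theta,\Theta]=0$ in $H^3(\LL)$.
\end{prop}
\begin{proof}
The brackets $[\theta_Z,\theta_Z]$ and $[\theta_Z,\theta_L]$ vanish, because no vertex can receive an output of $\theta_Z$. By \eqref{count}, the component of $[\Theta,\Theta]$ in $H^3(\LL_2)$ is $2[\gamma,\theta_L+\nu^{-1}\theta_Z]$. Up to a factor, it is the cochain sending $v\in E$ to the result of letting $\gamma(v,-)$ act on both factors of
\[ (C+\nu^{-1}1\ox1)\ox\delta_\pi. \]
If $v=f\in Z$, then $\gamma(v,-)=\nu H_f$. If $v=xf$, the result is $(x\ox1+1\ox x)\ox(H_f\ox1+1\ox H_f)\delta_\pi$. In both cases we get zero, by \eqref{invariance}.

The component in $H^3(\LL_1)$ is $[\gamma,\gamma]+[\theta_L,\theta_L]$. The Jacobiator of $\gamma$ vanishes when one argument lies in $Z$, because $H_f$ is a derivation of $\gamma$. So $[\Theta,\Theta]$ is a class $\phi\in\HH^3(L)$. By \eqref{leading}, its image in $HH^3(U(E))$ is again $\phi$.

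Let $B=B_0\ox A$. Define $\rho_0:\e\to B_0$ by $x\mapsto x$ and $1\mapsto\kappa$, and let $\rho:U(E)\to B$ be the algebra map extending $\rho_0\ox\mathrm{id}$. By Lemmas~\ref{casimir}(ii) and~\ref{joseph}, and our choice of $\nu$,
\[ \rho\bigl((\theta+\gamma)(vf,wg)\bigr)=\lambda\,\rho_0(v)\circ\rho_0(w)\,\{f,g\}\qquad\text{for all }v,w\in\e. \]
The right side represents the pull-back of the Hochschild cocycle $(bf,b'g)\mapsto\frac\lambda2bb'\{f,g\}$ of $B$. So the two first-order deformations have the same class in $HH^2(U(E),B)$, and $\rho$ extends to a homomorphism between them.

It follows that their second-order obstructions have the same image in $HH^3(U(E),B)$. Indeed, the difference of the two images is the coboundary of the order $\hbar^2$ failure of a lift of this homomorphism to be multiplicative. The obstruction for $B$ vanishes, since $HH^3(A)=0$. Hence $\rho_*\phi=0$.

Finally, $L=\g\ox A$ is a direct summand of the $L$-module $B$. So $\phi=0$ in $H^3(L,L)$, and therefore in $\HH^3(L)$, by Proposition~\ref{coh}(b).
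\end{proof}

\begin{proof}[Proof of Theorem~\ref{obstructed}]
The part of $\LL$ with $p=q=0$ is an $L_\infty$ subalgebra, and it maps to $\mathfrak T(L)$. So the obstruction in $HH^3(U(L))$ is, up to a nonzero factor, the image of $[\theta_L,\theta_L]$. By Proposition~\ref{square} this class equals $-[\gamma,\gamma]$, which is a nonzero multiple of
\[ \nu\sum_{\rm cyc}(x_1,x_2)\,x_3\{\{f_1,f_2\},f_3\}. \]
This is nonzero in $H^3(L,L)$, by Proposition~\ref{coh}(b).
\end{proof}

\subsection{The higher obstructions}
By Proposition~\ref{square}, $D=[\Theta,-]$ is a differential on $H^\bullet(\LL)$. By Lemma~\ref{normal}(i), its image in degree $3$ consists of normalized classes.

\begin{prop}\label{exact}
Every normalized class $o\in H^3(\LL)$ with $Do=0$ lies in $D\,H^2(\LL)$.
\end{prop}
\begin{proof}
We grade by the \emph{weight} $2p+q$. Inputs of type $Z$ contribute a factor $\Lambda^p\DD$, on which the differential does not act. So Lemma~\ref{low} and Proposition~\ref{coh} give the following complete list of components of $H^3(\LL)$.
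\[
\begin{array}{c|c|l}
\text{weight}&(k,p,q)&\text{component}\\ \hline
0&(1,0,0)&\HH^3(L)\\
1&(1,0,1)&\HH^3(A)\\
1&(2,0,1)&T\ox\delta\\
2&(2,1,0)&\DD\ox\HH^0(M)\\
3&(1,1,1)&\DD\ox\HH^2(A)\\
4&(1,2,0)&\Lambda^2\DD\ox T\\
4&(2,1,2)&(\DD\ox\delta)^{\Sy_2}\\
7&(1,3,1)&\Lambda^3\DD
\end{array}
\]

A graph contributing to $[\Theta,-]$ has at most one internal edge of type $Z$, since such an edge must join the two vertices other than the copies of $\mu$. Hence
\[ D=\partial+D_{-1}+(\text{terms not lowering the weight}). \]
Here $\partial$ has weight $-2$, and inserts $c$ into an input of type $Z$. The term $D_{-1}$ has weight $-1$. It either feeds an output of type $Z$ into $\nu\mu_1$, or inserts an output of $\nu^{-1}\theta_Z$ into an input of type $Z$. On the components above, $\partial$ is the Koszul differential which converts one factor $\DD$ into the corresponding element of $\HH^2(A)$.

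Let $o_w$ be the component of $o$ of weight $w$. We remove these components in increasing order of $w$, by subtracting classes in the image of $D$.

\emph{Weight $0$.} By Proposition~\ref{coh}(b), $\partial$ maps the component $\DD\ox T$ of $H^2(\LL)$ onto $\HH^3(L)$. So we may assume $o_0=0$.

\emph{Weight $1$.} The component in $\HH^3(A)$ vanishes, by Lemma~\ref{normal}(iii) and Proposition~\ref{coh}(a). So $o_1\in T\ox\delta$.

Identify $T$ with $\Omega^1$ by $H_f\leftrightarrow df$. Let $\delta^{i,j}=\Omega^i\ox\delta\ox\Omega^j$, where $\Omega^j$ is attached to the second factor of $X\times X$. Let $d_1,d_2$ be the commuting de Rham differentials in the two factors, and $\sigma$ the flip. Locally, as a module over functions on the second factor, $(\delta^{\bullet,j},d_1)$ is the Koszul complex of two polynomial variables. So it is exact at $i=0$ and $i=1$. The same holds for $d_2$.

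The weight zero part of $Do=0$ is the equation $D_{-1}o_1+\partial o_2=0$ in $\HH^2(M)$. Take its Cartan restriction on $(h_1f,h_2g)$, and the coefficient of $h_1\ox h_2$. The term $\partial o_2$ drops out, since $(h_1,h_2)=0$. What remains is
\[ d_2o_1=\sigma(d_2o_1)=d_1(\sigma o_1)\quad\text{in }\delta^{1,1}. \]
Applying $d_1$ gives $d_2d_1o_1=0$. Hence $d_1o_1=0$, and so $o_1=d_1b$ for some $b\in\delta$. The equation now reads $d_1d_2(b-\sigma b)=0$, which gives $b=\sigma b$.

Thus $b$ is a class of type $(2,0,2)$ in $H^2(\LL)$. We have $\partial b=0$, and $D_{-1}b$ is a nonzero multiple of $o_1$, because $\nu\ne0$. So we may assume $o_1=0$.

\emph{Higher weights.} The lowest nonzero component of $o$ is killed by $\partial$. In weight $2$, the map $\partial$ is injective, by Cartan restriction on $(h_1f,h_1g)$. In weight $3$, its kernel is $\partial\Lambda^2\DD$, by Proposition~\ref{coh}(a), so $o_3$ can be removed. In weights $4$ and $7$, it is given by the injective maps
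\[ \Lambda^2\DD\ox T\to\DD\ox\DD\ox T,\qquad\DD\ox\delta\to\HH^2(A)\ox\delta,\qquad\Lambda^3\DD\to\Lambda^2\DD\ox\DD. \]
Hence what is left of $o$ is zero.
\end{proof}

\section{Quantization to all orders}\label{s:all}

\subsection{The Maurer--Cartan element}
Define the \emph{size} of an operation to be $p+q+k-1$. Call a series $\sum_{n\ge1}\hbar^n\Pi_n$ in $\LL'$ \emph{admissible} if the mixed components of $\Pi_n$ have size at most $n$, and the pure components have size at most $n+2$.

\begin{thm}\label{mc}
There is an admissible Maurer--Cartan element $\Pi=\sum_{n\ge1}\hbar^n\Pi_n$ of $\LL'$ with $\Pi_1=\Theta$.
\end{thm}
\begin{proof}
Let $F(\Pi)=d\Pi+\frac12[\Pi,\Pi]+\cdots$ be the curvature. We first check that $F(\Pi)$ is admissible if $\Pi$ is. By \eqref{count}, the size of a graph is at most the sum of the sizes of its vertices, minus twice the number $e_Z$ of its internal edges of type $Z$. The size of $\mu$ is zero. Suppose that the graph has $r$ pure vertices. If it also has a mixed vertex, then $e_Z\ge r$, since it is connected. If not, then it is pure and $e_Z\ge r-1$. In both cases we get the required bound.

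The series $\hbar\Theta$ is admissible: $c,\mu_1,\theta_L$ have size $1$, and $\mu_2,\theta_Z$ are pure of size $3$. By Proposition~\ref{square} and Lemma~\ref{normal}(ii), it extends to an admissible solution modulo $\hbar^3$.

Now let $n\ge3$, and suppose that $\Pi$ is admissible, with $F(\Pi)=\hbar^no+O(\hbar^{n+1})$. The Bianchi identity at order $\hbar^n$ gives $do=0$. At order $\hbar^{n+1}$ it shows that $[\Theta,o]$ is exact. By Proposition~\ref{exact}, there is a $2$-cocycle $b$ such that $o+[\Theta,b]$ is exact.

By Lemma~\ref{low}, the components of $H^2(\LL)$ have either $k=1$ and $p\le2$, or $k=2$ and $p=0$. So the mixed ones have size at most $2$, and the pure ones have size $3$. By Lemma~\ref{normal}(i), we may therefore choose $b$ so that $\hbar^{n-1}b$ is admissible. Since $2(n-1)>n$, we have
\[ F(\Pi+\hbar^{n-1}b)=\hbar^n(o+[\Theta,b])+O(\hbar^{n+1}). \]
By Lemma~\ref{normal}(ii), the leading term is removed by an admissible correction of order $\hbar^n$. This step changes $\Pi$ only in orders $n-1$ and $n$, so the process converges.
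\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Add $\mu$ to the image of $\Pi$ in $\mathfrak T(E)[[\hbar]]$. The result is a bivector which solves the untwisted Maurer--Cartan equation. We now rescale $Z$ by $\hbar$: we move each term of order $n$ and type $(p,q)$ to the order
\[ e=n+p-q. \]
The quantity $p-q$ is additive under composition, so the equation is preserved.

By admissibility, a mixed term satisfies $e\ge2p+k-1$. A pure bivector has $p=2$ and $q=k$, so it satisfies $e\ge k+1$. Thus $e\ge0$, and each order $e$ receives only finitely many terms, all with $k\le e+1$. The terms with $e=0$ have $p=0$, $k=1$ and $n=q\le1$. They are $\mu$ and $c$, and their sum is the bracket $\widehat\mu$ of $\Lh$.

We have therefore obtained a Maurer--Cartan element
\[ \widehat\mu+\hbar\varpi_1+\hbar^2\varpi_2+\cdots\in\mathfrak T(\Lh)[[\hbar]]. \]
Applying $\UU^{\widehat\mu}$ gives an associative product on $U(\Lh)[[\hbar]]$ which deforms the usual one.

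The bivector $\varpi_1$ has $p=0$, and its component with $q=0$ is the image of $\theta_L$. By \eqref{leading}, the first-order class therefore maps to the class of $\theta+\psi$ in $H^2(\Lh,U(L))$, for some $G$-invariant cocycle $\psi:\Lambda^2L\to L$. By \eqref{harrison}, $\psi$ is exact. The class of $\theta$ is nonzero by Lemma~\ref{casimir}(iii). This completes the proof.\qed

\appendix
\section{Proof of Theorem~\ref{properad}}\label{appendix}
For given $a$ and $k$, write $R=A^{\ox(a+k)}$, $I=J_{a+k}$ and $S=A^{\ox k}$. In any properad containing $\Diff(-,1)$, composition with functions makes the operations of type $(a,k)$ into a complex of $R$-modules. Call such a complex \emph{torsion} if every cohomology class is killed by a power of $I$.

\subsection{The local cohomology of $\EE$}
Since $R$ is free over $S$, we have $\EE(a,k)=R\Hom_S(R,S)$. Hence
\[ H^j_I(\EE(a,k))=\varinjlim_n\Ext^j_S(R/I^n,S). \]
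The module $R/I^n$ has a finite filtration whose quotients are finitely generated projective modules over $A=S/J_k$. So these groups vanish unless $j=2k-2$. In that degree they are $\Hom_S(R/I^n,\delta_k)$, because $R/I^n$ is $J_k$-torsion. Thus
\begin{equation}\label{localcoh}
R\Gamma_I\,\EE(a,k)\simeq\Diff(a,k)[2-2k].
\end{equation}

\subsection{The construction}
Let $K$ be the Koszul complex over $R$ of a finite set of generators of $I$. Let $\PP^0$ be the operad $\Diff(-,1)$, regarded as a properad with no operations for $k\ge2$.

Given $\PP^r\to\EE$, consider all $a,k,j$ and all pairs $(z,y)$ in which $z\in\Hom^j_R(K,\PP^r(a,k))$ is a cocycle and $y\in\Hom_R^{j-1}(K,\EE(a,k))$ is a primitive of its image. For each pair, freely adjoin one operation for each basis element of $K$. These operations form an element
\[ \widetilde y\in\Hom_R^{j-1}(K,\PP^{r+1}(a,k)), \]
which we call a \emph{cell} of stage $r$. We set $d\widetilde y=z$ and send $\widetilde y$ to $y$. Let $\PP=\bigcup_r\PP^r$.

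Since $K$ has a finite basis, the map $\Hom_R(K,\PP(a,k))\to\Hom_R(K,\EE(a,k))$ has the lifting property which characterizes surjective quasi-isomorphisms. In particular $\PP\to\EE$ is surjective. The Koszul complexes of powers of the generators are obtained from $K$ by finitely many cones. Passing to the limit over these powers, as in \cite{DG}, gives
\begin{equation}\label{equivalence}
R\Gamma_I\,\PP(a,k)\simeq R\Gamma_I\,\EE(a,k).
\end{equation}

\subsection{The complexes $\PP(a,k)$ are torsion}
As a graded space, $\PP(a,k)$ is a direct sum over connected graphs whose vertices are labelled either by cells or by $\PP^0$. Adjacent $\PP^0$-vertices can always be composed, since each has a single output. After inserting identities, we may assume that every edge and every leg meets exactly one $\PP^0$-vertex.

Assign to a graph the multiset of the stages of its cells. Compare these multisets by their multiplicities, starting from the highest stage. This is a well-ordering. The differential is the sum of the Koszul differentials of the cells and of terms replacing one cell by cells of earlier stages. So it preserves the resulting filtration, and only the Koszul differentials survive in the associated graded.

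Torsion complexes are closed under extensions, filtered colimits and direct summands. It is therefore enough to treat a single graph, before taking coinvariants by its automorphisms. The complex attached to it is a module over the ring of functions on a product of copies of $X$, one for each edge and leg.

Each vertex defines an ideal of this ring, namely that of the locus where the points on its edges and legs coincide. For a cell, the generators of this ideal act null-homotopically. For a $\PP^0$-vertex, they act locally nilpotently. The graph is connected, so the sum of these ideals is the ideal of the small diagonal, which contains $I$. Hence the complex is torsion.

\subsection{Conclusion}
Since $\PP(a,k)$ is torsion and $J_k\subset I$, the left arrow of \eqref{zigzag} is a quasi-isomorphism. The kernel of $\Hom_\CC(A^{\ox a},\Ce_k)\to\EE(a,k)$ is built from finitely many modules, on each of which some element of $J_k$ is invertible. So this map is an isomorphism after applying $R\Gamma_I$. By \eqref{equivalence}, the same holds for the right arrow of \eqref{zigzag}. Its source is torsion. So by \eqref{localcoh} it identifies the cohomology of $\PP(a,k)$ with the torsion submodule $\Diff(a,k)$ of $\Hom_\CC(A^{\ox a},\delta_k)$, placed in degree $2k-2$.

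Finally, composition with a polydifferential operator at an input is $S$-linear. Composition at an output is a differential operator between $S$-modules, and such operators extend uniquely to localizations. Both therefore act on all three terms of \eqref{zigzag} and commute with its arrows. This completes the proof of Theorem~\ref{properad}.\qed

\end{document}
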